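\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\partial}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}
\newtheorem{conj}[thm]{\sc Conjecture}

\numberwithin{equation}{section}

\title{A short proof of the strong Arnold chord conjecture\\ for strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kang showed that every closed Legendrian submanifold in the boundary of a strictly convex domain in $\R^{2n}$, $n\geq2$, has a Reeb chord shorter than every periodic Reeb orbit, provided that the minimal periodic orbits have a Morse-Bott component. We give a short proof which does not need the Morse-Bott hypothesis. It uses Gromov's classical argument for holomorphic discs in $\C^n$, with a boundary condition that is translated along a periodic Reeb orbit.
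\end{abstract}

\section{Introduction}

The following is known as the strong form of Arnold's chord conjecture \cite{Arn86}.

\begin{conj}\label{conj:chord}
Let $n\geq 2$. For any contact form defining the standard contact structure on $S^{2n-1}$, each closed Legendrian submanifold has a Reeb chord whose endpoints are distinct.
\end{conj}

Mohnke \cite{Moh01} proved that a chord always exists, but his chord may be a periodic orbit meeting the Legendrian only once. An example of Hutchings \cite[Remark 1.3.(b)]{Kan23} shows that Conjecture \ref{conj:chord} needs a hypothesis on the contact form. Ziltener \cite{Zil16} established it for the round sphere. Kang \cite[Theorem 1.2]{Kan23} established it for positively curved convex hypersurfaces whose set of minimal periodic orbits has a Morse-Bott component. His proof combines Rabinowitz Floer homology, gluing, SFT compactness and the computation of the symplectic homology capacity of convex domains in \cite{AK22,Iri22}. Cant \cite{Can26} removed the Morse-Bott hypothesis for $n=2$, using Gutt-Hutchings capacities and an embedding construction of Edtmair \cite{Edt24} based on global surfaces of section. Further results, for special classes of domains or Legendrians, can be found in \cite{CM18,KZ24,FL26}.

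We equip $\R^{2n}=\C^n$ with $\lambda=\frac12\sum_i(x_idy_i-y_idx_i)$ and $\omega=d\lambda$. A convex domain is a compact convex set $C$ with smooth boundary and with the origin in its interior. We call it strictly convex if each tangent hyperplane of $\p C$ meets $C$ in a single point. This is weaker than positive curvature. Let $\phi^t$ be the Reeb flow of the contact form $\lambda|_{\p C}$. It has a periodic orbit \cite{Rab78,Wei78}, and the least period $\A_{\min}(\p C)>0$ is attained by compactness. A Reeb chord of action $t>0$ of a Legendrian submanifold $\Lambda\subset\p C$ is an orbit segment from a point $q\in\Lambda$ to a point $\phi^t(q)\in\Lambda$.

\begin{thm}\label{thm:chord}
Let $C\subset\R^{2n}$, $n\geq2$, be a strictly convex domain. Every nonempty closed Legendrian submanifold $\Lambda\subset\p C$ has a Reeb chord of action strictly less than $\A_{\min}(\p C)$. The endpoints of such a chord are necessarily distinct.
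\end{thm}

This contains Kang's theorem and extends Cant's to all dimensions. The analytic input is limited to the Fredholm theory of $\bar\p$ on the disc, Gromov compactness for discs, and the monotonicity lemma, all for the standard complex structure on $\C^n$. There is no Floer homology, gluing or SFT, no index theory of Reeb orbits, and no perturbation of $C$ or $\Lambda$.

Let $\gamma$ be a periodic orbit of action $T=\A_{\min}(\p C)$, and suppose that $\Lambda$ has no chord of action less than $T$. We reach a contradiction in three steps.

\begin{enumerate}[(1)]
\item Mohnke's construction (Section \ref{sec:Mohnke}) gives Lagrangian submanifolds $L\cong\Lambda\times S^1$ of $C$ on which the periods of $\lambda$ are multiples of a number $\sigma$ arbitrarily close to $T$.
\item Let $\Gamma$ be the orbit $\gamma$ traversed backwards. In Section \ref{sec:discs} we study holomorphic discs $v$ with $v(z)+s\Gamma(z)\in L$ on the boundary, where $s\geq0$. Convexity bounds their energy by $T-T(1-s)^2$, so a disc must bubble off as $s$ increases. There is only enough energy for one bubble. Hence, if we constrain two boundary points to lie on the two factors of $\Lambda\times S^1$, one of the constraints survives the bubbling.
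\item As $\sigma\to T$ the bubble takes all the energy, and strict convexity forces the remaining boundary loop $v+s\Gamma$ to approach $\Gamma$. This is incompatible with the surviving constraint (Section \ref{sec:proof}).
\end{enumerate}

Several ingredients are borrowed. Step 1 is from \cite{Moh01}. The scheme of Step 2 is Gromov's \cite{Gro85}, in the quantitative form that Sikorav \cite{Sik91} used for Lagrangians in a cylinder; their equation corresponds to a round circle $\Gamma$. Discs with boundary on loops of Lagrangians were studied in \cite{AS01}. The energy bound rests on the inequality behind Clarke's dual action principle \cite{Cla79}. Constraints at several marked points are the device of the cup-length estimates of Hofer and Floer \cite{Hof88,Flo89}. Placing the base point of the orbit off $\Lambda$, and the constraints away from that point, parallels a choice made in \cite{Kan23}. What appears to be new is the use of the Reeb orbit itself as the perturbation term in Gromov's equation, together with the treatment of the equality case by two marked points.

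\begin{rem}\label{rem:intro}
The hypotheses of Theorem \ref{thm:chord} cannot be dropped.
\begin{enumerate}[(a)]
\item Convexity alone is not enough, as Cant observed \cite[Section 1]{Can26}. If $\p C\subset\C^2$ contains $\{|z_1|=1,\ |z_2|\leq2\}$, then every Reeb orbit through the Legendrian knot $\{(z,\bar z)\mid |z|=1\}$ is a circle meeting the knot exactly once.
\item For $n=1$ a single point is a counterexample. The assumption $n\geq2$ is implicit in \cite{Kan23}.
\end{enumerate}
\end{rem}

\section{Preliminaries}

We write $D\subset\C$ for the closed unit disc and $B_r(x)\subset\C^n$ for the open ball of radius $r$ about $x$. The energy of a map $v$ is $E(v)=\frac12\int|\nabla v|^2$. Holomorphic discs are smooth up to the boundary, and they satisfy
\begin{equation}\label{eq:energy}
E(v)=\int_Dv^*\omega=\int_{\p D}v^*\lambda.
\end{equation}

\subsection{Three classical facts}

The first fact is Gromov compactness for the inhomogeneous Cauchy-Riemann equation.

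\begin{thm}[\cite{Gro85}]\label{thm:compact}
Let $L\subset\C^n$ be a closed Lagrangian submanifold such that every nonconstant holomorphic disc with boundary on $L$ has energy at least $\sigma>0$. Let $\Gamma:D\to\C^n$ be smooth, let $s_k\to s$ in $\R$, and let $u_k:(D,\p D)\to(\C^n,L)$ be smooth maps such that the maps $v_k=u_k-s_k\Gamma$ are holomorphic with bounded energy. After passing to a subsequence, there are a finite set $Z\subset\p D$ and a smooth map $u:(D,\p D)\to(\C^n,L)$ such that $u_k\to u$ in $C^\infty_{\rm loc}(D\setminus Z)$, the map $v=u-s\Gamma$ is holomorphic, and
\[
E(v)+\sigma\cdot\#Z\leq\liminf_{k\to\infty}E(v_k).
\]
\end{thm}

This is convergence modulo bubbling \cite[Theorem 4.6.1]{MS12}, see also \cite[Section 2.5]{FZ15}, applied as usual to the graphs $z\mapsto(z,u_k(z))$. Extend $\Gamma$ to $\C$ with compact support. The graphs have boundary on $\p D\times L$ and stay in a compact set by the maximum principle. They are holomorphic for the image of the standard complex structure under $(z,x)\mapsto(z,x+s_k\Gamma(z))$, which is tamed by $M\,dx\wedge dy\oplus\omega$ for large $M$. A bubble of a sequence of graphs lies in a fibre $\{z\}\times\C^n$, so it is a nonconstant holomorphic disc with boundary on $L$. Thus each bubble point lies on $\p D$ and absorbs energy at least $\sigma$ from $u_k$, and equally from $v_k$, since $\Gamma$ is smooth.

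The second fact is the monotonicity lemma with boundary; see also \cite[Section 3.4]{CEL10}.

\begin{lem}[{\cite[Proposition 4.7.2]{Sik94}}]\label{lem:mono}
For every closed Lagrangian submanifold $L\subset\C^n$ there are $r_0,\kappa>0$ with the following property. Let $S\subset\C$ be a compact connected domain with piecewise smooth boundary, and let $w:S\to\C^n$ be a nonconstant holomorphic map passing through a point $y\in L$. If $0<r\leq r_0$ and $w(\p S)\cap B_r(y)\subset L$, then $E(w)\geq\kappa r^2$.
\end{lem}

The third fact is the homotopy invariance of Smale's degree modulo two.

\begin{lem}[\cite{Sma65}]\label{lem:degree}
Let $X$ be a second countable Banach manifold, $Y$ a Banach space, and $F:[0,3]\times X\to Y$ a smooth map such that each $F(s,\cdot)$ is Fredholm of index zero. Suppose that $F(0,\cdot)$ has exactly one zero, that this zero is regular, and that $F(3,\cdot)$ has no zero. Then $F^{-1}(0)$ is not compact.
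\end{lem}

\begin{proof}
Suppose that it is compact. Since Fredholm maps are locally proper, $F$ is proper on a closed neighborhood $U$ of $F^{-1}(0)$. For small $y\in Y$, the compact set $F^{-1}(y)\cap U$ then lies in any prescribed neighborhood of $F^{-1}(0)$. So it lies in the relative interior of $U$, it misses $\{3\}\times X$, and by the inverse function theorem it meets $\{0\}\times X$ in exactly one point, which is regular for $F(0,\cdot)$. By the Sard-Smale theorem we can take $y$ to be a regular value of $F$. We obtain a compact one-manifold with exactly one boundary point, which is impossible.
\end{proof}

\subsection{Periodic orbits on convex hypersurfaces}

Convexity enters the proof only through the next lemma.

\begin{lem}\label{lem:convex}
Let $C$ be a convex domain and let $\gamma:\R/T\Z\to\p C$ be a periodic Reeb orbit.
\begin{enumerate}[(a)]
\item For all $x\in C$ and all $t$ we have $\omega(x,\dot\gamma(t))\leq2$.
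\item If $C$ is strictly convex and $c\in\C^n$ satisfies $\gamma(t)+c\in C$ for all $t$, then $c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The linear form $\omega(\cdot,\dot\gamma(t))$ vanishes on $T_{\gamma(t)}\p C$, and $\omega(\gamma(t),\dot\gamma(t))=2\lambda(\dot\gamma(t))=2$. So $\{x\mid\omega(x,\dot\gamma(t))=2\}$ is the tangent hyperplane at $\gamma(t)$. The domain lies on the side of it which contains the origin, and (a) follows.

In the situation of (b), part (a) gives $\omega(c,\dot\gamma(t))\leq0$. This function of $t$ has integral zero over $\R/T\Z$, so it vanishes. Hence $\gamma(t)+c$ is a point of $C$ on the tangent hyperplane at $\gamma(t)$, and it must equal $\gamma(t)$.
\end{proof}

\subsection{Mohnke's Lagrangians}\label{sec:Mohnke}

Let $\Lambda\subset\p C$ be a closed Legendrian submanifold with no Reeb chord of action less than $T$. Consider the continuous map
\[
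\Phi:\Lambda\times[0,T]\times[0,1]\to C,\qquad \Phi(q,t,r)=\sqrt r\,\phi^t(q).
\]

\begin{lem}[\cite{Moh01}]\label{lem:Mohnke}
The map $\Phi$ is an injective immersion on $\Lambda\times(0,T)\times(0,1]$. If $\beta\subset(0,T)\times(0,1]$ is a smooth simple closed curve enclosing area $\sigma$, then $L=\Phi(\Lambda\times\beta)$ is a closed Lagrangian submanifold on which the periods of $\lambda$ lie in $\sigma\Z$.
\end{lem}

\begin{proof}
The point $\Phi(q,t,r)$ determines $r$ and $\phi^t(q)$. An equality $\phi^t(q)=\phi^{t'}(q')$ with $t>t'$ would give a chord of action $t-t'<T$, so $\Phi$ is injective on the stated set. It is an immersion there because the radial direction is transverse to $\p C$ and the Reeb direction is not tangent to the Legendrian $\phi^t(\Lambda)$. Finally $\Phi^*\lambda=r\,dt$. This form is closed on $\Lambda\times\beta$, and its integral over $\beta$ is $\pm\sigma$.
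\end{proof}

\section{Proof of the theorem}

\subsection{Discs with a translated boundary condition}\label{sec:discs}

Let $C$ be a convex domain and let $\gamma:\R/T\Z\to\p C$ be a periodic Reeb orbit. Fix a smooth nondecreasing function $\tau:[0,2\pi]\to[0,T]$ which equals $0$ on $[0,\pi]$ and equals $T$ near $2\pi$. Set
\[
\Gamma(e^{i\theta})=\gamma(-\tau(\theta)),
\]
and extend $\Gamma$ in any way to a smooth map $D\to\C^n$. The loop $\Gamma|_{\p D}$ is constant, equal to $\gamma(0)$, on the open upper half circle $I\subset\p D$. Fix two distinct points $z_1,z_2\in I$. A prime will denote the derivative in $\theta$. Since $\Gamma'=-\tau'\,\dot\gamma(-\tau)$, Lemma \ref{lem:convex}.(a) shows that every continuous loop $u:\p D\to C$ satisfies
\begin{equation}\label{eq:Gamma}
-\int_0^{2\pi}\omega(u,\Gamma')\,d\theta\leq 2T,\qquad\text{while}\qquad\int_{\p D}\Gamma^*\lambda=-T.
\end{equation}

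\begin{prop}\label{prop:disc}
Let $L\subset C$ be a closed Lagrangian submanifold on which the periods of $\lambda$ lie in $\sigma\Z$, where $\sigma>T/2$. Let $N_1,N_2\subset L$ be closed submanifolds of complementary dimensions which meet transversely in exactly one point. Then there are $s\geq0$ and a holomorphic map $v:D\to\C^n$ such that
\begin{enumerate}[(i)]
\item $v(z)+s\Gamma(z)\in L$ for all $z\in\p D$,
\item $E(v)+T(1-s)^2\leq T-\sigma$,
\item $v(z_j)+s\Gamma(z_j)\in N_j$ for at least one $j\in\{1,2\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be the Banach manifold of maps $u\in W^{1,4}(D,\C^n)$ such that $u|_{\p D}$ is a contractible loop in $L$, $u(z_1)\in N_1$ and $u(z_2)\in N_2$. Define
\[
F:[0,3]\times X\to L^4(D,\C^n),\qquad F(s,u)=\bar\p(u-s\Gamma).
\]
The boundary loops have Maslov index zero. By the Riemann-Roch theorem \cite[Theorem C.1.10]{MS12}, each $F(s,\cdot)$ is therefore Fredholm of index $n-\operatorname{codim}_LN_1-\operatorname{codim}_LN_2=0$.

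Let $F(s,u)=0$. Then $u$ is smooth by elliptic regularity, and $v=u-s\Gamma$ is holomorphic. We have $\int_{\p D}u^*\lambda=0$, because $\lambda|_L$ is closed and $u|_{\p D}$ is contractible in $L$. Using \eqref{eq:energy}, an integration by parts, and \eqref{eq:Gamma}, we find
\begin{equation}\label{eq:key}
\begin{split}
E(v)&=\frac12\int_0^{2\pi}\omega(u-s\Gamma,u'-s\Gamma')\,d\theta\\
&=\int_{\p D}u^*\lambda-s\int_0^{2\pi}\omega(u,\Gamma')\,d\theta+s^2\int_{\p D}\Gamma^*\lambda\\
&\leq 2sT-s^2T=T-T(1-s)^2.
\end{split}
\end{equation}

For $s=3$ the right-hand side is negative, so $F(3,\cdot)$ has no zero. For $s=0$ it vanishes, so the only zero of $F(0,\cdot)$ is the constant map to the point $p\in N_1\cap N_2$. An element of the kernel of the linearization at this zero is a holomorphic map with boundary values in the linear Lagrangian $T_pL$. Hence it is constant, and its value lies in $T_pN_1\cap T_pN_2=\{0\}$. As the index is zero, this zero is regular.

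By Lemma \ref{lem:degree}, some sequence $(s_k,u_k)$ in $F^{-1}(0)$ has no convergent subsequence. We may assume that $s_k\to s$. By \eqref{eq:energy}, nonconstant holomorphic discs with boundary on $L$ have energy at least $\sigma$. So Theorem \ref{thm:compact} applies and gives $Z$, $u$ and $v=u-s\Gamma$, which satisfy (i) and, by \eqref{eq:key},
\[
E(v)+\sigma\cdot\#Z\leq T-T(1-s)^2.
\]
The set $Z$ is nonempty, since otherwise a subsequence would converge in $[0,3]\times X$. This proves (ii). Since $2\sigma>T$, the set $Z$ is a single point. Therefore $z_j\notin Z$ for some $j$, and $u(z_j)=\lim u_k(z_j)\in N_j$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:chord}}\label{sec:proof}

Let $\gamma$ be a periodic Reeb orbit of action $T=\A_{\min}(\p C)$. Suppose that $\Lambda$ has no chord of action less than $T$, and let $\Phi$ be as in Section \ref{sec:Mohnke}.

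\paragraph{The Lagrangians and the constraints.}
The orbit $\gamma$ meets $\Lambda$ at most once. After a time shift we may thus assume that $x_0:=\gamma(0)\notin\Lambda$. As $\phi^T(x_0)=x_0$, we also have $x_0\notin\phi^T(\Lambda)$. By the injectivity in Lemma \ref{lem:Mohnke}, at most one point of $\Lambda$ is carried to $x_0$ by the flow in a time $t\in(0,T)$. Since $\dim\Lambda\geq1$, we can pick a point $q\in\Lambda$ which is not. Then $x_0$ does not belong to the compact set
\[
K=\Phi\big(\Lambda\times\{0,T\}\times[0,1]\big)\cup\Phi\big(\{q\}\times[0,T]\times[0,1]\big),
\]
which contains the origin. Choose $\delta>0$ such that the closure of $B_\delta(x_0)$ is disjoint from $K$. By compactness, there is $\eta>0$ with
\begin{equation}\label{eq:eta}
\Phi^{-1}(B_\delta(x_0))\subset\Lambda\times[\eta,T-\eta]\times[\eta,1].
\end{equation}

For large $k$, let $\beta_k$ be the boundary of the rectangle $[\frac1k,T-\frac1k]\times[\frac1k,1]$, with each corner rounded off within distance $\frac1k$. It encloses an area $\sigma_k$ with $\sigma_k\to T$. Put
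\[
L_k=\Phi(\Lambda\times\beta_k),\qquad N_{1,k}=\Phi\big(\Lambda\times\{(\tfrac T2,\tfrac1k)\}\big),\qquad N_{2,k}=\Phi(\{q\}\times\beta_k).
\]
For large $k$ these satisfy the hypotheses of Proposition \ref{prop:disc}, and $\beta_k$ meets $[\eta,T-\eta]\times[\eta,1]$ exactly in the top side $[\eta,T-\eta]\times\{1\}$. In view of \eqref{eq:eta} and $N_{2,k}\subset K$, there is thus a $k_0$ such that for all $k\geq k_0$
\begin{equation}\label{eq:local}
L_k\cap B_\delta(x_0)=L_{k_0}\cap B_\delta(x_0),\qquad (N_{1,k}\cup N_{2,k})\cap B_\delta(x_0)=\emptyset.
\end{equation}

Let $s_k$ and $v_k$ be given by Proposition \ref{prop:disc}. Passing to a subsequence, we may assume that (iii) holds with the same $j$ for all $k$. Since $\Gamma\equiv x_0$ on $I$, the holomorphic maps $w_k:=v_k+s_kx_0$ satisfy
\begin{equation}\label{eq:w}
w_k(I)\subset L_k,\qquad w_k(z_j)\notin B_\delta(x_0).
\end{equation}

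\paragraph{The maps $w_k$ converge to $x_0$ in $W^{1,2}$.}
Property (ii) gives $s_k\to1$ and $E(v_k)\to0$. The maps $v_k$ are uniformly bounded by (i) and the maximum principle. By the Poincar\'e inequality, a subsequence converges in $W^{1,2}(D)$ to a constant $c$. By the trace theorem, $v_k+s_k\Gamma\to c+\Gamma$ in $L^2(\p D)$. These loops lie in the closed set $C$, so $c+\Gamma(z)\in C$ for almost every $z\in\p D$, and then for every $z\in\p D$ by continuity. Lemma \ref{lem:convex}.(b) gives $c=0$. Hence $w_k\to x_0$ in $W^{1,2}(D)$.

\paragraph{The contradiction.}
For $\rho>0$ consider the half disc and the arc
\[
S_\rho=\{z\in D\mid |z-z_j|\leq\rho\},\qquad a_\rho=\{z\in D\mid|z-z_j|=\rho\}.
\]
By Fubini's theorem, a subsequence of $w_k$ converges to $x_0$ in $W^{1,2}(a_\rho)$, and hence uniformly on $a_\rho$, for almost every small $\rho$. Fix such a $\rho$ with $S_\rho\cap\p D\subset I$. Let $r_0$ and $\kappa$ be the constants of Lemma \ref{lem:mono} for the fixed Lagrangian $L_{k_0}$, and let $r=\min\{r_0,\delta/3\}$.

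For large $k$ we have $w_k(a_\rho)\subset B_r(x_0)$. By \eqref{eq:w}, the restriction of $w_k$ to $S_\rho\cap\p D$ is then a path in $L_k$ which starts in $B_r(x_0)$ and leaves $B_{3r}(x_0)$. So it passes through a point $y_k$ with $|y_k-x_0|=2r$. The ball $B_r(y_k)$ is disjoint from $w_k(a_\rho)$ and is contained in $B_\delta(x_0)$. Hence \eqref{eq:local} gives
\[
y_k\in L_{k_0},\qquad w_k(\p S_\rho)\cap B_r(y_k)\subset L_{k_0}.
\]
Lemma \ref{lem:mono} now yields $E(v_k)\geq E(w_k|_{S_\rho})\geq\kappa r^2$ for all large $k$, contradicting $E(v_k)\to0$.

Thus $\Lambda$ has a chord of action less than $\A_{\min}(\p C)$. If its endpoints were equal, it would be a periodic orbit of action less than $\A_{\min}(\p C)$, so they are distinct. \qed

\begin{rem}
Strict convexity was used only to show that $c=0$. The conclusion of Theorem \ref{thm:chord} therefore holds for every convex domain $C\subset\R^{2n}$, $n\geq2$, having a minimal periodic orbit that admits no nontrivial translate inside $C$. In the example of Remark \ref{rem:intro}.(a), the orbits through the knot are translates of one another.
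\end{rem}

\end{document}
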